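\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\corr}{\mathrm{CORR}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\xc}{xc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}
\newcommand{\funcs}{\mathcal{L}}
\newcommand{\zeros}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The Extension Complexity of the Correlation Polytope\\ is $2^n$ up to a Polynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We prove that the $n\times n$ correlation polytope has extension complexity $\Omega(2^n/n^{1.14})$. Since the
    polytope has $2^n$ vertices, this determines the base of the exponential growth, for which the best lower bound
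    had been $1.5$, due to Kaibel and Weltge. More generally, the convex hull of any $N$ of its vertices has extension
    complexity $\Omega(N/n^{1.14})$. The proof is elementary and needs nothing from polyhedral theory beyond linear
    programming duality. Its core is a pair of packing inequalities for the rectangles in the slack matrix of the
    Boros--Hammer inequalities.
\end{abstract}

\section{Introduction}

The \emph{extension complexity} $\xc(P)$ of a polytope $P$ is the least $f$ such that some polyhedron with $f$ facets
can be mapped affinely onto $P$. It measures how many inequalities a linear program for $P$ needs if auxiliary
variables are allowed. Writing the points of $P$ as convex combinations of the vertices shows that $\xc(P)$ is at most
the number of vertices. For the \emph{correlation polytope}
\[
    \corr(n) := \conv\{xx^{\top} : x\in\{0,1\}^n\}
\]
this gives $\xc(\corr(n))\le 2^n$, and one may ask how much can be saved over this trivial formulation.

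Fiorini et al.~\cite{FioriniMPTW15} proved $\xc(\corr(n))\ge 2^{\Omega(n)}$ by combining the framework of
Yannakakis~\cite{Yannakakis91} with results on the unique-disjointness matrix~\cite{Razborov92,Wolf03}. The work of
Braun and Pokutta~\cite{BraunP13} gives the bound $1.24^n$, and Kaibel and Weltge~\cite{KaibelW15} raised it to $1.5^n$
by bounding the rectangle covering number of the same matrix. To our knowledge, no larger base has been obtained since.
Sergeev~\cite{Sergeev26} recently showed that this covering number is at most $n^{O(1)}1.5^n$, and that the (partially
defined) unique-disjointness matrix has a completion of nonnegative rank $O(1.89^n)$. So the covering number of that
matrix cannot give a base above $1.5$, and no argument that uses only its prescribed entries can reach the base $2$.
Nevertheless, a conjecture of Vandaele et al.~\cite{VandaeleGGT16}, based on computations, would imply that
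$\xc(\corr(n))$ equals $2^n$.

In this paper we show that at most a small polynomial factor can be saved. We prove
\[
    \xc(\corr(n)) \ \ge\ \frac{2^n}{180\,n^{3/2}} \qquad\text{for all } n\ge 1,
\]
which exceeds $1.5^n$ for $n\ge 37$, and we prove $\xc(\corr(n))=\Omega(2^n/n^{\gamma})$ for every
$\gamma>\frac12+\log_3 2=1.1309\ldots$ In fact, Theorem~\ref{thm:main} gives a corresponding bound for the convex hull
of any set of vertices of $\corr(n)$. Whether the polynomial factor can be removed altogether is not decided here.

We retain the idea of valid sets from~\cite{KaibelW15}, but replace unique disjointness by a family of inequalities
with arbitrary integer coefficients. The central new step is Lemma~\ref{lem:packing}. Roughly, it says that the more
vertices a valid set pairs with each inequality, the fewer inequalities it can pair with each vertex.

\section{The Main Proof}
\label{sec:proof}

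We write $[n]:=\{1,\dotsc,n\}$ and use $\scalprod{\cdot}{\cdot}$, $\|\cdot\|$ and $e_1,\dotsc,e_n$ for the standard
scalar product, norm and basis of $\R^n$. Throughout this section, $X\subseteq\{0,1\}^n$ is a fixed set with $|X|\ge 2$
and barycenter $\bar x:=\frac{1}{|X|}\sum_{x\in X}x$. We put
\[
    \corr(X):=\conv\{xx^{\top}:x\in X\}
    \qquad\text{and}\qquad
    \kappa(X):=\frac{4}{|X|}\sum_{x\in X}\|x-\bar x\|^2=4\sum_{i=1}^n\bar x_i(1-\bar x_i).
\]
We have $1\le\kappa(X)\le n$, where the first inequality follows from
$\kappa(X)=\frac{2}{|X|^2}\sum_{x,x'\in X}\|x-x'\|^2\ge 2(1-\frac{1}{|X|})$.

Let $\funcs$ be the set of all affine functions $\ell(x)=\scalprod{a}{x}+b$ on $\R^n$ with $a\in\Z^n$ and $b\in\Z$. We
call $a$ the \emph{linear part} of $\ell$. For $\ell\in\funcs$ and $x\in X$, let
\[
    s(\ell,x):=\tfrac12\,(\ell(x)-1)(\ell(x)-2).
\]
As $\ell(x)$ is an integer, we have $s(\ell,x)\ge 0$. These are the inequalities of Boros and Hammer~\cite{BorosH93}.

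The proof has three ingredients. The first turns an extended formulation into a nonnegative factorization of $s$, the
second restricts the support of a single term of the factorization, and the third selects the functions $\ell$ over
which we sum. The first is the standard argument of Yannakakis~\cite{Yannakakis91}, included for completeness.

\begin{lemma}
    \label{lem:factorization}
    Let $f=\xc(\corr(X))$. There are functions $u_j\colon\funcs\to\R_{\ge0}$ and $v_j\colon X\to\R_{\ge0}$,
    $j\in[f]$, such that
    \begin{equation}
        \label{eq:factorization}
        s(\ell,x)=\sum_{j=1}^f u_j(\ell)\,v_j(x) \qquad\text{for all } \ell\in\funcs,\ x\in X.
    \end{equation}
\end{lemma}
\begin{proof}
    Write $\corr(X)=p(Q)$ with an affine map $p$ and $Q=\{z\in\aff(Q): g_j(z)\ge0 \text{ for } j\in[f]\}$, where the
    $g_j$ are affine functions. Let $C$ be the cone of all functions on $Q$ that are nonnegative combinations of
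    $g_1,\dotsc,g_f$. By linear programming duality, $C$ contains every affine function whose minimum over $Q$ is $0$.
    Since $|X|\ge2$, some coordinate $x_i$ is not constant on $X$. Then $z\mapsto p(z)_{ii}$ and
    $z\mapsto1-p(z)_{ii}$ both have minimum $0$ over $Q$, so their sum, the constant $1$, lies in $C$. Hence $C$
    contains every affine function that is nonnegative on $Q$.

    For $\ell\in\funcs$, the expression $s(\ell,x)$ has degree at most two in $x$, and $x_i=x_i^2$ holds on $X$. So
    there is an affine function $S_\ell$ on $\R^{n\times n}$ with $S_\ell(xx^{\top})=s(\ell,x)$ for all $x\in X$. It is
    nonnegative on $\corr(X)$, and therefore $S_\ell\circ p=\sum_j u_j(\ell)g_j$ on $Q$ for suitable $u_j(\ell)\ge0$.
    Finally, choose for each $x\in X$ a point $z^x\in Q$ with $p(z^x)=xx^{\top}$, and put $v_j(x):=g_j(z^x)$.
\end{proof}

\noindent
The role played by the disjoint pairs in~\cite{KaibelW15} is taken here by
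\[
    \zeros:=\{(\ell,x)\in\funcs\times X:\ell(x)=0\},
\]
on which $s$ is identically $1$. We call $R\subseteq\zeros$ \emph{valid} if
\[
    \ell(x')\notin\{1,2\} \qquad\text{for all } (\ell,x),\,(\ell',x')\in R.
\]
Since $\zeros$ is infinite, we measure its subsets by weights. Fix real numbers $\beta,\theta,\sigma$, independent of
$n$ and $X$, with
\begin{equation}
    \label{eq:parameters}
    1\le\beta<\log_2 3,\qquad 0<\theta<1,\qquad 1+\theta+\theta^2\ge2^{\beta},\qquad
    \sigma\ge3,\qquad \sigma^2\ge\frac{2\theta}{(1-\theta)^2}.
\end{equation}
Suitable $\theta$ and $\sigma$ exist for every $\beta$ in this range. The choice
$(\beta,\theta,\sigma)=(1,\frac58,3)$ satisfies~\eqref{eq:parameters} and already leads to the base $2$. Define a
probability distribution on $\Z^n$ by
\[
    \mu(a):=\prod_{i=1}^n\frac{1-\theta}{1+\theta}\,\theta^{|a_i|}.
\]
Under $\mu$, the coordinates are independent with mean $0$ and variance $2\theta/(1-\theta)^2\le\sigma^2$. Moreover,
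\begin{equation}
    \label{eq:shift}
    \mu(a+w)\ge\theta^{|w_1|+\dots+|w_n|}\,\mu(a) \qquad\text{for all } a,w\in\Z^n.
\end{equation}
A function $\ell\in\funcs$ with linear part $a$ receives the weight $\mu(\ell):=\mu(a)$, and so does each pair
$(\ell,x)\in\zeros$. For a set $T$ of vectors, functions or pairs, $\mu(T)$ denotes its total weight. All infinite sums
below have nonnegative terms and may thus be rearranged freely.

\begin{lemma}
    \label{lem:packing}
    For every valid set $R\subseteq\zeros$ there is a function $d\colon R\to\Z_{\ge0}$ such that
    \begin{align}
        \sum_{x\,:\,(\ell,x)\in R}2^{-d(\ell,x)} &\le 1 \qquad\text{for all } \ell\in\funcs, \label{eq:rows}\\
        \sum_{\ell\,:\,(\ell,x)\in R}\mu(\ell)\,2^{\beta d(\ell,x)} &\le 1 \qquad\text{for all } x\in X.
        \label{eq:columns}
    \end{align}
\end{lemma}
\begin{proof}
    For $(\ell,x)\in R$, let $I(\ell,x)$ be the set of all $i\in[n]$ for which there is an $x'$ with $(\ell,x')\in R$
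    such that $i$ is the \emph{smallest} index with $x'_i\ne x_i$. We put $d(\ell,x):=|I(\ell,x)|$.

    To prove~\eqref{eq:rows}, which is an instance of Kraft's inequality, fix $\ell$. To each $x$ with $(\ell,x)\in R$
    assign the subcube
    \[
        \{z\in\{0,1\}^n : z_i=x_i \text{ for all } i\in I(\ell,x)\},
    \]
    which has $2^{n-d(\ell,x)}$ elements. If $x\ne x'$ are two such points, the smallest index at which they differ
    belongs to both $I(\ell,x)$ and $I(\ell,x')$. So the subcubes are pairwise disjoint, and \eqref{eq:rows} follows.

    To prove~\eqref{eq:columns}, fix $x$ and let $\varepsilon_i:=1-2x_i\in\{-1,1\}$ for $i\in[n]$. To each $\ell$ with
    $(\ell,x)\in R$ and linear part $a$ assign the box
    \[
        B(\ell):=\Big\{a+\sum_{i=1}^n t_i\varepsilon_ie_i \;:\; t\in\{0,1,2\}^n,\ t_i=0 \text{ for all }
        i\notin I(\ell,x)\Big\}\subseteq\Z^n.
    \]
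    From~\eqref{eq:shift} and~\eqref{eq:parameters} we get
    \[
        \mu(B(\ell))\ \ge\ \mu(a)\,(1+\theta+\theta^2)^{d(\ell,x)}\ \ge\ \mu(\ell)\,2^{\beta d(\ell,x)}.
    \]
    Because $\mu(\Z^n)=1$, inequality~\eqref{eq:columns} follows once we know that the boxes are pairwise disjoint.

    Suppose that $(\ell,x),(\ell',x)\in R$ with $\ell\ne\ell'$, and that $B(\ell)$ and $B(\ell')$ have a common point,
    given by $t$ and $t'$, respectively. Both functions vanish at $x$, so their linear parts $a$ and $a'$ are distinct.
    Let $i$ be the \emph{largest} index with $a_i\ne a'_i$. By symmetry, we may assume $\varepsilon_i(a'_i-a_i)>0$. The
    $i$th coordinate of the common point gives $\varepsilon_i(a'_i-a_i)=t_i-t'_i$. Hence this number is $1$ or $2$, and
    $t_i>0$, which forces $i\in I(\ell,x)$. So there is an $x'$ with $(\ell,x')\in R$ that agrees with $x$ in all
    coordinates before $i$ and has $x'_i-x_i=\varepsilon_i$. Now $x'-x$ vanishes before position $i$, and $a'-a$
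    vanishes after position $i$. Using $\ell(x)=\ell(x')=\ell'(x)=0$, we find
    \begin{equation}
        \label{eq:corner}
        \ell'(x')=(\ell'-\ell)(x')-(\ell'-\ell)(x)=\scalprod{a'-a}{x'-x}=\varepsilon_i(a'_i-a_i)\in\{1,2\}.
    \end{equation}
    This is impossible, since $(\ell',x)$ and $(\ell,x')$ belong to the valid set $R$.
\end{proof}

\noindent
The contradiction in~\eqref{eq:corner} generalizes the observation in~\cite{KaibelW15} that a valid set cannot contain
both of the pairs obtained from a disjoint pair by adding the same new element to one side or the other. Scanning the
coordinates of the two arguments in opposite directions is borrowed from direct sum arguments in information
complexity, see~\cite{BarakBCR13}.

Next, we restrict attention to functions that are small at the barycenter of $X$. Let
\[
    \tau:=\tfrac{\sigma}{2}\sqrt{\kappa(X)},
\]
and note that $\tau\ge\frac32$.

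\begin{lemma}
    \label{lem:window}
    There is a set $L\subseteq\funcs$ such that, with $\zeros_L:=\zeros\cap(L\times X)$,
    \[
        \mu(L)\le5\tau,\qquad \mu(\zeros_L)\ge\tfrac34|X|,\qquad
        \sum_{\ell\in L}\sum_{x\in X}\mu(\ell)\,s(\ell,x)\le30\,\tau^3|X|.
    \]
\end{lemma}
\begin{proof}
    Let $h:=\frac12\lceil4\tau\rceil$, so that $2\tau\le h\le2\tau+\frac12\le\frac73\tau$, and let
    \[
        L:=\{\ell\in\funcs:-h\le\ell(\bar x)<h\}.
    \]
    As $2h$ is an integer, every $a\in\Z^n$ is the linear part of exactly $2h$ members of $L$. Thus
    $\mu(L)=2h\le5\tau$.

    Put $q(a):=\frac1{|X|}\sum_{x\in X}\scalprod{a}{x-\bar x}^2$. The coordinates of $a$ are independent and centered
    under $\mu$, so
    \begin{equation}
        \label{eq:variance}
        \sum_{a\in\Z^n}\mu(a)\,q(a)\ \le\ \frac{\sigma^2}{|X|}\sum_{x\in X}\|x-\bar x\|^2\ =\ \tau^2.
    \end{equation}
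    For each $a\in\Z^n$ and $x\in X$, exactly one $\ell\in\funcs$ with linear part $a$ vanishes at $x$. In particular,
    $\mu(\zeros)=|X|$. This $\ell$ has $\ell(\bar x)=-\scalprod{a}{x-\bar x}$, so it can lie outside $L$ only if
    $\scalprod{a}{x-\bar x}^2\ge h^2$. Markov's inequality and~\eqref{eq:variance} give
    $\mu(\zeros\setminus\zeros_L)\le|X|\tau^2/h^2\le\frac14|X|$, which is the second claim.

    For the third, we use $s(\ell,x)\le\frac12(\ell(x)-\frac32)^2$ and $\sum_{x\in X}(x-\bar x)=0$. If $\ell\in L$ has
    linear part $a$, then $|\ell(\bar x)-\frac32|\le h+\frac32\le\frac{10}3\tau$, and hence
    \[
        \sum_{x\in X}s(\ell,x)\ \le\ \frac{|X|}2\Big(\big(\ell(\bar x)-\tfrac32\big)^2+q(a)\Big)
        \ \le\ \frac{|X|}2\Big(\tfrac{100}9\tau^2+q(a)\Big).
    \]
    Multiply by $\mu(\ell)$ and sum over $L$. By~\eqref{eq:variance}, the result is at most
    $\frac{109}9h\tau^2|X|\le\frac{763}{27}\tau^3|X|\le30\,\tau^3|X|$.
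\end{proof}

\noindent
It remains to combine the three lemmas by H\"older's inequality.

\begin{theorem}
    \label{thm:main}
    For every $\gamma>\frac12+\log_3 2$ there is a constant $c_\gamma>0$ such that, for all $n\ge1$ and all
    $X\subseteq\{0,1\}^n$ with $|X|\ge2$,
    \[
        \xc(\corr(X))\ \ge\ c_\gamma\,\frac{|X|}{\kappa(X)^{\gamma}}.
    \]
    In particular, $\xc(\corr(n))\ge c_\gamma\,2^n/n^{\gamma}$. One may take $c_{3/2}=\frac1{180}$.
\end{theorem}
\begin{proof}
    Since $\kappa(X)\ge1$, we may assume $\gamma\le\frac32$. Then $\beta:=1/(\gamma-\frac12)$ lies in $[1,\log_23)$, and
    we choose $\theta$ and $\sigma$ according to~\eqref{eq:parameters}. Take $f$, $u_j$ and $v_j$ from
    Lemma~\ref{lem:factorization}, where we may assume that $u_j$ vanishes identically whenever $v_j$ does, and take $L$
    from Lemma~\ref{lem:window}. For $j\in[f]$, define
    \[
        U_j:=\sum_{\ell\in L}\mu(\ell)u_j(\ell),\qquad V_j:=\sum_{x\in X}v_j(x),\qquad
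        W_j:=\sum_{(\ell,x)\in\zeros_L}\mu(\ell)u_j(\ell)v_j(x).
    \]
    As $s=1$ on $\zeros$, equation~\eqref{eq:factorization} and Lemma~\ref{lem:window} show that these numbers are
    finite and satisfy
    \begin{equation}
        \label{eq:totals}
        \sum_{j=1}^fW_j=\mu(\zeros_L)\ge\tfrac34|X| \qquad\text{and}\qquad \sum_{j=1}^fU_jV_j\le30\,\tau^3|X|.
    \end{equation}

    Fix $j\in[f]$ and let $R:=\{(\ell,x)\in\zeros_L:u_j(\ell)v_j(x)>0\}$. For $(\ell,x),(\ell',x')\in R$ we have
    $s(\ell,x')\ge u_j(\ell)v_j(x')>0$, and so $\ell(x')\notin\{1,2\}$. Thus $R$ is valid. Let $d$ be the function
    provided by Lemma~\ref{lem:packing}. With all sums ranging over $(\ell,x)\in R$, we have
    \[
        \sum\mu(\ell)u_j(\ell)2^{-d(\ell,x)}\le U_j,\qquad
        \sum\mu(\ell)v_j(x)2^{\beta d(\ell,x)}\le V_j,\qquad
        \sum\mu(\ell)2^{-d(\ell,x)}\le\mu(L)\le5\tau.
    \]
    Here the first and third estimates come from~\eqref{eq:rows}, and the second from~\eqref{eq:columns}. Form the
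    geometric mean of the three summands with the weights $\frac1{\beta+1}$, $\frac1{\beta+1}$ and
    $\frac{\beta-1}{\beta+1}$, which are nonnegative and add up to $1$. The powers of $2$ cancel, and what remains is
    \[
        \mu(\ell)\big(u_j(\ell)v_j(x)\big)^{1/(\beta+1)}\ \ge\ \mu(\ell)u_j(\ell)v_j(x),
    \]
    where we used $u_j(\ell)v_j(x)\le s(\ell,x)=1$. H\"older's inequality (for $\beta=1$, the Cauchy--Schwarz
    inequality) therefore yields
    \[
        W_j^{\beta+1}\le(5\tau)^{\beta-1}\,U_jV_j.
    \]
    Together with~\eqref{eq:totals} and the convexity of $t\mapsto t^{\beta+1}$, this gives
    \[
        \big(\tfrac34|X|\big)^{\beta+1}\ \le\ \Big(\sum_{j=1}^fW_j\Big)^{\beta+1}
        \ \le\ f^{\beta}\sum_{j=1}^fW_j^{\beta+1}\ \le\ f^{\beta}\,(5\tau)^{\beta-1}\cdot30\,\tau^3|X|.
    \]
    Solving for $f$ and using $(\beta+2)/\beta=2\gamma$, we arrive at
    \[
        f\ \ge\ \left(\frac{(3/4)^{\beta+1}}{30\cdot5^{\beta-1}}\right)^{1/\beta}\frac{|X|}{\tau^{2\gamma}}
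        \ =\ \left(\frac{(3/4)^{\beta+1}}{30\cdot5^{\beta-1}}\right)^{1/\beta}
        \left(\frac2\sigma\right)^{2\gamma}\frac{|X|}{\kappa(X)^{\gamma}}.
    \]
    The factor in front of $|X|/\kappa(X)^\gamma$ depends only on $\gamma$. For $\gamma=\frac32$ and
    $(\beta,\theta,\sigma)=(1,\frac58,3)$ it equals $\frac9{16}\cdot\frac1{30}\cdot\frac8{27}=\frac1{180}$. The
    statement on $\corr(n)$ is the case $X=\{0,1\}^n$, in which $\kappa(X)=n$.
\end{proof}

\section{Remarks on Related Questions}

\subsubsection*{Consequences for Other Polytopes}

The cut polytope of the complete graph on $n+1$ nodes is linearly isomorphic to $\corr(n)$~\cite{DeSimone90}, so its
extension complexity lies between $\Omega(2^n/n^{1.14})$ and $2^n$ as well. Other choices of $X$ give further bounds
that are tight up to a polynomial factor. If $X$ is the set of $m\times m$ permutation matrices with $m\ge2$, then
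$\corr(X)$ is the \emph{quadratic assignment polytope} and $\kappa(X)=4(m-1)$. Its extension complexity thus lies
between $\Omega(m!/m^{1.14})$ and $m!$. The earlier lower bounds that we know of have the form $2^{\Omega(m)}$,
see~\cite{AuroraT20}. If $X$ consists of the vectors with exactly $k$ ones, where $0<k<n$, then $\kappa(X)\le4k$, and
the extension complexity lies between $\Omega\big(\binom nk/k^{1.14}\big)$ and $\binom nk$.

\subsubsection*{The Rectangle Covering Number}

Like the arguments in~\cite{BraunFPS15,Rothvoss17}, and unlike the one in~\cite{KaibelW15}, our proof uses the values
of the slacks and not just their zero pattern. Lemma~\ref{lem:packing}, however, depends only on the zero pattern, and
it also improves the purely combinatorial bound. Consider a covering of all nonincident pairs of a face and a vertex of
$\corr(n)$ by rectangles of nonincident pairs. Associate with each $\ell\in\funcs$ the (possibly empty) face on which
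$S_\ell$ vanishes. Then, for $X=\{0,1\}^n$, each rectangle determines a valid set $R\subseteq\zeros_L$, and these sets
cover $\zeros_L$. By H\"older's inequality, \eqref{eq:rows} and~\eqref{eq:columns}, each of them satisfies
\[
    \mu(R)^{\beta+1}\ \le\ \Big(\sum_{(\ell,x)\in R}\mu(\ell)2^{-d(\ell,x)}\Big)^{\beta}
    \sum_{(\ell,x)\in R}\mu(\ell)2^{\beta d(\ell,x)}\ \le\ (5\tau)^{\beta}\,2^n.
\]
As $\mu(\zeros_L)\ge\frac342^n$, the covering has at least $\frac34\big(2^n/(5\tau)\big)^{\beta/(\beta+1)}$ rectangles,
where $\tau=O(\sqrt n)$ for fixed $\beta$. For $\beta\to\log_23$, the base $2^{\beta/(\beta+1)}$ tends to
$2^{\log_63}=1.5295\ldots$ Hence the rectangle covering number of $\corr(n)$ is at least $1.529^n$ for large $n$. In
view of~\cite{Sergeev26}, it is exponentially larger than that of the unique-disjointness matrix. We do not know
whether it is $2^{n-o(n)}$.

\subsubsection*{The Remaining Gap}

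The conjecture in~\cite{VandaeleGGT16} states that the matrix with entries $(1-\scalprod{a}{x})^2$,
$a,x\in\{0,1\}^n$, has nonnegative rank $2^n$. We work with a different matrix and do not settle that conjecture.
Theorem~\ref{thm:main} also leaves open whether $\xc(\corr(n))$ equals $2^n$, or is at least $\Omega(2^n)$.

\end{document}
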